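\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,times,a4wide,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\G}{\mathbf{G}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\rhobar}{\bar{\rho}}
\newcommand{\Ht}{\widetilde{H}}
\newcommand{\Xtri}{\mathcal{X}_{\mathrm{tri}}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\BM}{\mathrm{BM}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
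\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Fit}{Fit}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\codim}{codim}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{conjecturestar}{Conjecture}
\newtheorem*{theoremstar}{Theorem}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\title[Big $R=T$ without vanishing conjectures]{Big $R=T$ theorems for completed homology without vanishing conjectures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Pi$ be a regular algebraic cuspidal automorphic representation of $\GL_n$ over a CM field $F$. For $\PGL_2$ and $p$ totally split, Molin identified the big Hecke algebra at $\Pi$ with an unrestricted Galois deformation ring, assuming a vanishing conjecture for completed homology and a conjectural compatibility with the $p$-adic local Langlands correspondence. We prove a big $R=T$ theorem, up to nilpotents, which assumes no conjecture. It holds for every $n$, allows $p$ to ramify in $F$, and covers whole irreducible components of the integral deformation space. We require a large residual image, and the conditions on $F$ under which local-global compatibility is known for torsion classes.
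\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $\G=\GL_n/F$, where $n\geq2$ and $F$ is an imaginary CM field with maximal totally real subfield $F^+$. Let $\Pi$ be a regular algebraic cuspidal automorphic representation of $\G(\A_F)$, with $p$-adic Galois representation $\rho\colon\Gamma_{F,S}\to\GL_n(E)$, and suppose that the reduction $\rhobar$ is absolutely irreducible. Two large rings are attached to $\rhobar$. One is its unrestricted deformation ring $R$. The other is the Hecke algebra $\T$ of the $\rhobar$-part $\Ht$ of the completed homology of $\G$. Scholze's work \cite{Sch15} provides a nilpotent ideal $J\subset\T$ and a surjection $R\to\T/J$. The following is expected when the tame level is small enough (see \cite{CE,Eme}).

\begin{conjecturestar}[Big $R=T$]
The rings $R$ and $\T$ are isomorphic. In particular, every deformation of $\rhobar$ defines a point of $\Spec\T$.
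\end{conjecturestar}

The defect $l_0=n[F^+:\Q]-1$ of $\G$ is positive, so classical points are not expected to be dense in $\Spec R$. The available results in this setting are conditional. Gee--Newton \cite{GN} deduce the conjecture at minimal level from the Calegari--Geraghty vanishing conjecture, the Calegari--Emerton codimension conjecture and a conjectural bound on Gelfand--Kirillov dimension. The main result of Molin \cite{Mol24} identifies the completions of $R$ and $\T$ at $\rho$ for the group $\PGL_2$, when $p$ is totally split, $\rho_v$ is irreducible for $v\mid p$, and $\operatorname{WD}(\rho_v)$ is generic for $v\in S$. It assumes that $\Ht$ lives in a single degree, and that patched completed homology is compatible with the $p$-adic local Langlands correspondence (see \cite{Iva} for recent work on compatibilities of this kind). Molin deduces a case of Venkatesh's conjecture from it. He has since constructed the predicted free action by another route \cite{Mol26}, which does not pass through $\T$.

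Here we dispense with all of these conjectures.

\begin{theoremstar}[Theorem \ref{main}]
Suppose that $F$, $p$ and $\rhobar$ satisfy Assumption \ref{ass}.
\begin{itemize}
\item[(a)] If $\operatorname{WD}(\rho_v)$ is generic for every $v\in S$, then every irreducible component of $\Spec R$ through $\rho$ lies in $\Spec\T$. Every $\overline{\Q}_p$-point of such a component has a non-zero eigenspace in completed cohomology.
\item[(b)] If the local lifting rings of $\rhobar$ at $S$ have irreducible spectra, then $R^{\red}\cong\T^{\red}$, and
\[
\codim\Ht=l_0-\big(\dim R-2-n^2[F^+:\Q]\big).
\]
\end{itemize}
\end{theoremstar}

The weight of $\Pi$ and its ramification at $p$ are arbitrary. When $p>n$ is totally split, the conditions on $F$ say that $F$ contains an imaginary quadratic field and $[F^+:\Q]\geq5$. Mazur's conjecture predicts that $\dim R=2+n^2[F^+:\Q]$, so in case (b) it is equivalent to the Calegari--Emerton codimension conjecture for $\Ht$.

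The theorem falls short of the full conjecture. It does not determine the nilpotents in the two rings, and it does not reach deformations lying on other local components than $\rho$. The isomorphism at $\rho$ in \cite{Mol24} is exact. We obtain an exact isomorphism with $\T/J$ at $\rho$ when $R$ is reduced there, for instance under the hypothesis $H^2(\Gamma_{F,S},\ad^0\rho)=0$ made in the second half of Molin's main theorem.

The proof starts from the patched completed homology of \cite{GN}, which is a complex $C$ over a patched deformation space $\Spec R_\infty$. Without a vanishing conjecture, the usual depth estimate does not show that $C$ is large. We replace it by three steps.

The first step uses Euler characteristics, in the spirit of Urban \cite{Urb}. Let $Y\subset\Spec R_\infty[1/p]$ be the closure of the crystalline components on which $C$ has non-zero Euler characteristic. A comparison of orbital integrals shows that $\rho\in Y$. The infinite fern of Gouv\^ea--Mazur and Chenevier \cite{Che11} then shows that $Y$ is a union of irreducible components. (Hellmann--Margerin--Schraen \cite{HMS} combine the fern with patching in defect zero.)

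The homology of $C$ is not finitely generated over $R_\infty$, so density of the fern does not by itself give a non-zero fibre at any further point. The second step is a semicontinuity theorem (Proposition \ref{semi}): if the closed fibre of a family of Iwasawa modules has dimension at most $N$, and a dense set of fibres have dimension $N$, then all fibres do. Its proof is modelled on the theorems of Bombieri and Siu on Lelong numbers, and uses the Ma--Schwede bound for symbolic powers \cite{MS}.

The third step supplies the bound on the closed fibre. For $\GL_2$, Sorgdrager \cite{Sor} bounded the dimension of a Banach representation with infinitesimal character by studying symbols of Casimir operators, and he treats families in \cite{SorT}. We carry his method over to $\GL_n$, using the argument of Laumon and Ginzburg for the isotropy of the global nilpotent cone \cite{Gin}. Infinitesimal characters are obtained from algebraic vectors as in \cite{DPS}. Like Ivan\v{c}i\'c--McDonald \cite{IM}, we reach $\GL_n$ through the boundary of $\mathrm{U}(n,n)$.

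\subsection*{Outline}
Section \ref{s2} fixes notation and proves the algebraic preliminaries, including semicontinuity. Section \ref{s3} states the results on Galois representations which we take from the literature. Section \ref{s4} bounds the closed fibre of completed homology. Section \ref{s5} contains the patching argument, the fern and the main theorem.

\section{Setup and preliminaries}\label{s2}
Let $E/\Q_p$ be a finite extension with integers $\O$, uniformiser $\varpi$ and residue field $k$. We enlarge $E$ when convenient. Put
\[
G=\prod_{v\mid p}\GL_n(F_v),\qquad K=\prod_{v\mid p}\GL_n(\O_{F_v}),\qquad N=[F:\Q]\,\frac{n(n-1)}2 .
\]

\subsection{Locally symmetric spaces and Hecke algebras}\label{setup}
We use the spaces $X_U$ and the conventions of \cite[\S2]{ACC}. Thus $\dim X_U=n^2[F^+:\Q]-1=2q_0+l_0$. Homology is the Pontryagin dual of cohomology with dual coefficients, and has the dual Hecke action.

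Let $S$ be a finite set of finite places, stable under complex conjugation $c$, containing the places above $p$ and those where $\Pi$ ramifies. We enlarge it so that, if $v\notin S$ has residue characteristic $l$, then either $l$ splits in an imaginary quadratic subfield of $F$, or $l$ is unramified in $F$ and $S$ contains no $l$-adic place. Fix a tame level $U^p$, hyperspecial outside $S$, such that $KU^p$ is good and $\Pi^{U^p}\neq0$.

\begin{assumption}\label{ass}
We assume the following throughout.
\begin{itemize}
\item[(i)] $p>n$, $\zeta_p\notin F$, and $p$ splits in an imaginary quadratic subfield $F_0\subset F$.
\item[(ii)] For each place $\bar v\mid p$ of $F^+$ there is another place $\bar v'\mid p$ such that the remaining places above $p$ satisfy $\sum_{\bar v''}[F^+_{\bar v''}:\Q_p]>\frac12[F^+:\Q]$.
\item[(iii)] $\rhobar$ is decomposed generic, and $\rhobar|_{\Gamma_{F(\zeta_p)}}$ is absolutely irreducible with enormous image \cite[\S4.3, \S6.2]{ACC}.
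\end{itemize}
\end{assumption}

Let $\m$ be the maximal ideal of the spherical Hecke algebra $\T^S$ defined by $\rhobar$, and put
\[
\Ht=\bigoplus_i\Ht_i,\qquad \Ht_i=\varprojlim_{K'\subset K}H_i(X_{K'U^p},\O)_\m .
\]
This is a finitely generated $\O[[K]]$-module. Let $\T$ be the closure of the image of $\T^S$ in $\End_{\O[[K]]}(\Ht)$.

For a dominant weight $\lambda$ and inertial types $\tau=(\tau_v)_{v\mid p}$, let $\sigma(\lambda,\tau)=V_\lambda\otimes\sigma(\tau)$ be the dual of the coefficient system attached to $(\lambda,\tau)$ in \cite{Hev}, with the dual lattice $\sigma^\circ(\lambda,\tau)$. Here $\sigma(\tau)$ is a smooth representation of $K$, trivial when $\tau$ is trivial. The $V_\lambda$ are the irreducible algebraic representations of $G$, and $V_\lambda^\circ$ is a Weyl module. The groups $H_i(X_{KU^p},\sigma(\lambda,\tau))_\m$ vanish for $i\notin[q_0,q_0+l_0]$, and $\Pi$ contributes to them for some $(\lambda,\tau)$ \cite[Thm.~2.4.10]{ACC}.

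\subsection{Iwasawa modules}\label{iwasawa}
Let $K_0$ be a uniform pro-$p$ group with $[K_0,K_0]\subset K_0^{p^2}$, and put $K_m=K_0^{p^m}$. Let $\Lambda=\O[[K_0]]$, with maximal ideal $\n$. Then $\gr_\n\Lambda$ is a commutative polynomial ring. In this subsection and the next, $R$ is any complete Noetherian local $\O$-algebra with residue field $k$, and all modules over $R[[K_0]]$ are finitely generated.

The dimension of such a module $M$ is the degree of growth of $\len M/(\m_R+\n)^iM$. We use the following standard facts (see \cite{Ven} and \cite[Appendix]{GN}).
\begin{itemize}
\item The dimension of an extension is the larger of the two dimensions. Dimension is unchanged by shrinking $K_0$, and can be computed over $\Lambda$ if $M$ is finite over $\Lambda$.
\item If $z\in\m_R$ then $\dim M/zM\geq\dim M-1$, with equality if $z$ is injective on $M$.
\item For a finite $\Lambda$-module $M$, the number $\codim M=1+\dim K_0-\dim M$ is the least $j$ with $\Ext^j_\Lambda(M,\Lambda)\neq0$, and all these $\Ext$ modules have dimension at most $\dim M$.
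\item The Artin--Rees lemma holds for ideals of $R$, and for $\n$ on finite $\Lambda$-modules.
\end{itemize}

\begin{lemma}\label{dev}
Fix a proper ideal $\fb\subset R$ and an integer $d$. Call $M$ small if $\dim M/\fb M\leq d$.
\begin{itemize}
\item[(i)] Subquotients and extensions of small modules are small.
\item[(ii)] If $z\in\fb$ and $0\to M/zM\to M'\to M[z]\to0$ is exact, then $M$ is small if and only if $M'$ is.
\end{itemize}
\end{lemma}
\begin{proof}
If $M_1\subset M$, the Artin--Rees lemma makes $M_1/\fb M_1$ a subquotient of some $M/\fb^aM$. The latter is filtered by quotients of finite sums of copies of $M/\fb M$. This gives (i) for submodules, and the other cases are clear. Part (ii) follows, since $M$ and $M/zM$ agree modulo $\fb$.
\end{proof}

By repeated use of (ii), the homology of a complex is small if and only if the homology of its Koszul complex on elements of $\fb$ is small.

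\begin{lemma}\label{growth}
Let $M$ be a finite $\Lambda$-module of dimension at most $d$, and $V$ a finite-dimensional continuous $E$-representation of $K_0$. Then $\dim_E\Tor_j^{\O[[K_m]]}(M,V)=O(p^{m(d-1)})$.
\end{lemma}
\begin{proof}
We may assume that $M$ is $\O$-torsion-free, so that $\mathcal M=\gr(M/\varpi)$ has dimension at most $d-1$ over $\gr k[[K_0]]=k[\xi_1,\dots,\xi_D]$. Reducing modulo $\varpi$ and taking a filtered resolution, it suffices to bound $\Tor_j^{k[\xi]}(\mathcal M,k[\xi]/(\xi_1^{p^m},\dots,\xi_D^{p^m}))$. A graded free resolution of $\mathcal M$ shows that this lives in degrees at most $Dp^m+O(1)$. It is also the homology of a Koszul complex on $\mathcal M$, which in these degrees has total dimension $O(p^{m(d-1)})$.
\end{proof}

\subsection{Semicontinuity of fibre dimension}
Let $M$ be an $R[[K_0]]$-module with $\dim M/\m_RM\leq N$. If $\p$ is a prime with $\dim R/\p=1$, then $\dim M/\p M\leq N+1$. We say that $M$ is \emph{large at $\p$} if equality holds. For a finite $\Lambda$-module $X$ of dimension at most $N$, put
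\[
e(X)=\lim_i\ N!\,i^{-N}\len(X/\n^iX).
\]
This is an integer, additive in exact sequences, and positive exactly when $\dim X=N$.

\begin{proposition}\label{semi}
Suppose that $R$ is an $\O$-flat domain, and that $M$ is large at a Zariski dense set of closed points of $\Spec R[1/p]$. Then $M$ is large at every one-dimensional prime of $R$.
\end{proposition}
\begin{proof}
Write $\dim R=h+1$; we may assume $h\geq1$. Choose a Noether normalisation $B=\O[[x_1,\dots,x_h]]\subset R$, with maximal ideal $\fb$. Put $X_i=M/\n^iM$, and choose multiples $\nu=\nu_i$ of $h$ with $\nu_i\sim i^N/(4\cdot N!)$. Since $\dim M/\fb M\leq N$, there is an integer $c_0$ such that the $B$-module $X_i$ is generated by $c_0\nu$ elements for all large $i$.

\emph{Step 1. For each $L\geq1$, we have $\Fit^B_\nu(X_i)\subset\fb^{L\nu}$ for all large $i$.}

By density and Chevalley's lemma, there are finitely many large points of $\Spec R[1/p]$ whose contractions to $B$ have intersection $I\subset\fb^{hL}$. Let $E'/E$ be a finite Galois extension containing their residue fields, with integers $\O'$ and uniformiser $\varpi'$. Put $B'=B\otimes_\O\O'$. Then $IB'=\q_1\cap\dots\cap\q_s$, where the $\q_a$ are distinct primes of height $h$, each the kernel of a map $B'\to\O'$ induced by a large point $R\to\O'$. Choose $c_1$ with $\varpi^{c_1}\in\q_a+\bigcap_{b\neq a}\q_b$ for all $a$, and put $j=2c_1+L$.

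Fix $a$, and let $M'$ be the maximal $\O'$-torsion-free quotient of $M\otimes_R\O'$. Then $M'/\varpi'$ has dimension $N$, so has multiplicity at least $1$ over the residue field of $\O'$. Multiplication by $\varpi^j/\varpi'$ embeds it in $M'/\varpi^j$. By Artin--Rees, its image in $M'/(\varpi^j,\n^i)$ has dimension at least $(1+o(1))i^N/N!$ over that field. Hence $M'/(\varpi^j,\n^i)$ has a free $\O'/\varpi^j$-summand of rank $3\nu$ for large $i$. So $X_i\otimes_BB'$ surjects onto $(B'/(\q_a,\varpi^j))^{3\nu}$, and
\[
\Fit_\nu(X_i)\subset(\q_a,\varpi^j)^{2\nu}\subset\q_a^\nu+\varpi^{j\nu}B'.
\]
Let $f\in\Fit_\nu(X_i)$, and write $f\equiv\varpi^{j\nu}f_a \pmod{\q_a^\nu}$. There are $\beta_a\in\bigcap_{b\neq a}\q_b^\nu$ with $\beta_a\equiv\varpi^{2c_1\nu}\pmod{\q_a^\nu}$. Thus $f-\varpi^{L\nu}\sum_a\beta_af_a$ lies in every $\q_a^\nu$, hence in the symbolic power $(IB')^{(\nu)}$.

The theorem of Ma--Schwede \cite[Thm.~7.4]{MS} states that a radical ideal $\mathfrak a$ of an excellent regular ring, whose minimal primes have height at most $h$, satisfies $\mathfrak a^{(hm)}\subset\mathfrak a^m$ for all $m$. It gives $(IB')^{(\nu)}\subset\fb^{L\nu}B'$. Therefore $f\in\fb^{L\nu}B'\cap B=\fb^{L\nu}$.

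\emph{Step 2. We have $e(M/\m_R^jM)\gg j^{h+1}$.}

Let $V\supset B$ be the discrete valuation ring of the $\fb$-adic order, which has uniformiser $\varpi$. Apply Step 1 with $c_0L$ in place of $L$. The module $X_i\otimes_BV$ has at most $c_0\nu$ elementary divisors. After the $\nu$ largest are removed, their valuations still sum to at least $c_0L\nu$. So $X_i\otimes_BV$ surjects onto $(V/\varpi^L)^\nu$. Some $\nu$ elements of $X_i$ map to a basis, and $B/\fb^L$ embeds in $V/\varpi^L$. Hence $\len(X_i/\fb^LX_i)\geq\nu\len(B/\fb^L)$. Letting $i\to\infty$ gives $e(M/\fb^LM)\geq\frac14\len(B/\fb^L)$, which proves the claim because $\fb R$ is $\m_R$-primary.

\emph{Step 3.} Suppose that $M$ is not large at $\p$. The $R/\p$-torsion submodule of $M/\p M$ is killed by a power of $\m_R$. The quotient by it has dimension at most $N-1$ modulo any power of $\m_R$. So $e(M/(\p+\m_R^j)M)$ is bounded in $j$.

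The only possible embedded prime of a power of $\p$ is $\m_R$. By Chevalley's lemma, the symbolic and ordinary powers of $\p$ therefore define the same topology. Swanson's theorem \cite{Swa} then gives $c_2$ with $\p^{(c_2j)}\subset\p^j\subset\m_R^j$ for all $j$. The modules $\p^{(a)}/\p^{(a+1)}$, for $a<c_2j$, are torsion-free over $R/\p$ and have total rank $O(j^h)$. If $z\in\m_R\setminus\p$, a finite torsion-free $R/\p$-module of rank $b$ is generated by $b\cdot\len(R/(\p,z))$ elements. Thus $R/\m_R^j$ has a filtration with $O(j^h)$ graded pieces, each a quotient of $R/(\p+\m_R^j)$. Tensoring with $M$ gives $e(M/\m_R^jM)=O(j^h)$, which contradicts Step 2.
\end{proof}

\begin{lemma}\label{dimformula}
Suppose that $R$ is a domain of positive dimension, and that $M$ is large at all one-dimensional primes in a non-empty open subset of $\Spec R$. Then $\dim M=\dim R+N$.
\end{lemma}
\begin{proof}
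Cutting by a system of parameters gives $\leq$. For $\geq$ we induct on $\dim R$, the case $\dim R=1$ being the definition. The $R$-torsion in $M$ is killed by a single non-zero element, so after shrinking the open set we may assume that $M$ is torsion-free. Choose a height one prime $\q$ in the open set. A non-zero element of $\q$ is injective on $M$, so $\dim M\geq1+\dim M/\q M=1+\dim R/\q+N$.
\end{proof}

\subsection{Pencils of nilpotent matrices}
Here varieties are over $\bar k$. Call a pair of $n\times n$ matrices \emph{nilpotent} if all their linear combinations are nilpotent.

\begin{lemma}\label{pencil}
Let $O_1,O_2$ be nilpotent conjugacy classes. The nilpotent pairs in $O_1\times O_2$ form a variety of dimension at most $\frac12(\dim O_1+\dim O_2)+\binom n2$.
\end{lemma}
\begin{proof}
Let $L$ be the function field of an irreducible component, and $(x_1,x_2)$ its generic point. Put $x_3=-x_1-x_2$, and let $O_3$ be its class. Choose distinct $u_1,u_2,u_3\in\bar k$. The matrix $\phi=\sum x_i/(u-u_i)$ over $L(u)$ is nilpotent, so it is strictly upper triangular for some full flag. Extend this flag to a flag of subbundles on $\mathbb P^1_L$, given locally by invertible matrices $h$.

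Let $\partial\in\operatorname{Der}_{\bar k}(L)$, extended by $\partial u=0$. The form $\tr(\phi\,\partial h\,h^{-1})\,du$ is unchanged when $h$ is multiplied on the right by an upper triangular matrix. It is therefore globally defined. It is regular at $\infty$ because $\sum x_i=0$, and has at most simple poles at the $u_i$. With $h_i=h(u_i)$, the residue theorem gives $\sum_i\tr(x_i\,\partial h_i\,h_i^{-1})=0$.

Write $x_i=g_ie_ig_i^{-1}$, with $g_i\in\GL_n(L)$ and $e_i$ strictly upper triangular over $\bar k$. By the Bruhat decomposition we may take $h_i=g_ib_iw_i$, with $b_i$ upper triangular and $w_i$ a permutation matrix. Since $\tr(e_i\,\partial b_i\,b_i^{-1})=0$, we obtain $\sum_i\tr(e_ig_i^{-1}dg_i)=0$ in $\Omega_{L/\bar k}$. Its exterior derivative says that the map
\[
\operatorname{Der}_{\bar k}(L)\to\bigoplus_i\mathfrak{gl}_n(L)/\mathfrak z(e_i),\qquad\partial\mapsto(g_i^{-1}\partial g_i)_i
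\]
has isotropic image for the non-degenerate form $\sum_i\tr(e_i[\,\cdot\,,\cdot\,])$. The map is injective, because the entries of the $x_i$ generate $L$. So the component has dimension at most $\frac12\sum_i\dim O_i$, and $\dim O_3\leq n(n-1)$.
\end{proof}

\begin{lemma}\label{chain}
Let $\Phi$ raise matrix entries to the power $p^f$, with $f\geq1$. Let $Z$ be the variety of tuples $(y_0,\dots,y_d)$ such that $y_d=\Phi(y_0)$ and each pair $(y_l,y_{l+1})$ is nilpotent. Then $\dim Z\leq d\binom n2$.
\end{lemma}
\begin{proof}
We may fix the classes $O_l$ of the $y_l$, and then $O_d=O_0$. Choose $\eta\in O_0(\mathbb F_p)$, with centraliser $H$. By Lemma \ref{pencil} and homogeneity, for fixed $y_{l+1}$ the possible $y_l$ have dimension at most $\binom n2+\frac12(\dim O_l-\dim O_{l+1})$. So the variety $Z'$ of chains of nilpotent pairs in these classes ending at $\eta$ has dimension at most $d\binom n2$.

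The pairs $(g,y)\in\GL_n\times Z$ with $y_0=g\eta g^{-1}$ have dimension $\dim Z+\dim H$. Map them to $Z'$ by $(g,y)\mapsto\Phi(g)^{-1}y\Phi(g)$. On a fibre, $g$ determines $y$, and $\Phi(g)^{-1}g$ lies in a fixed coset of $H$. The Lang map is finite, so the fibres have dimension at most $\dim H$.
\end{proof}

\section{Galois deformation theory}\label{s3}
\subsection{Local deformation rings}\label{local}
For $v\in S$, let $R_v$ be the unrestricted lifting ring of $\rhobar_v$. We take $E$ large enough that the components of each $\Spec R_v[1/p]$ are geometrically irreducible. If $v\nmid p$, then $R_v$ is reduced and $\O$-flat, of pure relative dimension $n^2$ \cite[Thm.~2.5]{Sho}. If $v\mid p$, then $\sigma=\sigma(\lambda,\tau)$ determines a reduced $\O$-flat quotient $R_v(\sigma)$, of pure relative dimension $n^2+[F_v:\Q_p]\binom n2$ if non-zero \cite{Kis,Hev}. Its points are potentially semistable with the Hodge--Tate weights attached to $\lambda$. For $\sigma=V_\lambda$ it is the crystalline lifting ring.

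Let $v\mid p$, and let $r$ be a crystalline lift with regular weights. Call $r$ \emph{$\varphi$-generic} if the eigenvalues of its linearised Frobenius satisfy $\varphi_i/\varphi_j\notin\{1,q_v\}$ for $i\neq j$. A \emph{refinement} is an ordering of these eigenvalues. It defines a character $\delta=(z^{h_i}\operatorname{unr}(\varphi_i))_i$ of $(F_v^\times)^n$, with the Hodge--Tate weights $h_i$ in the non-critical order. For $w$ in the absolute Weyl group, $w\cdot\delta$ is obtained by permuting the $h_i$ and keeping the $\varphi_i$. Call $r$ \emph{benign} if it is $\varphi$-generic and all its refinements are non-critical.

The trianguline variety $X_{\mathrm{tri},v}$ of \cite{BHS17} is a reduced closed subspace of the rigid space of pairs consisting of a lift of $\rhobar_v$ and a character of $(F_v^\times)^n$.

\begin{theorem}\label{tri}
Let $v\mid p$.
\begin{itemize}
\item[(i)] Benign points form a dense Zariski open subset of the rigid generic fibre of $R_v(V_\lambda)$.
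\item[(ii)] If $r$ is $\varphi$-generic and $\delta$ comes from a refinement, then $(r,\delta)\in X_{\mathrm{tri},v}$. If $r$ is benign, this is a smooth point of dimension $n^2+[F_v:\Q_p]\binom{n+1}2$, and $(r,w\cdot\delta)\notin X_{\mathrm{tri},v}$ for $w\neq1$.
\item[(iii)] If $r$ is benign, the images of the tangent spaces of $X_{\mathrm{tri},v}$ at its refinements span the tangent space of $R_v[1/p]$ at $r$.
\end{itemize}
\end{theorem}
\begin{proof}
For (i), see \cite{Che13,Nak}. For (ii), see \cite[Thm.~2.6]{BHS17} and \cite[Thm.~4.2.3]{BHS19}. Part (iii) is due to Chenevier \cite{Che11} and Nakamura \cite{Nak}; see also \cite{HMS}.
\end{proof}

\subsection{Galois representations attached to torsion classes}
Let $R$ again be the universal deformation ring of $\rhobar\colon\Gamma_{F,S}\to\GL_n(k)$. A choice of universal lifting makes it an $R_v$-algebra for each $v\in S$.

\begin{theorem}\label{lgc}
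The following hold at every good level, for every $S$ as in \S\ref{setup}, modulo an ideal of the relevant Hecke algebra whose degree of nilpotence is bounded in terms of $n$ and $F$.
\begin{itemize}
\item[(i)] The $\m$-localised Hecke algebra of $H_*(X_U,\O/\varpi^s)$ carries a deformation of $\rhobar$ with the expected Frobenius polynomials. At Taylor--Wiles level $Q$, with residue characteristics split in $F_0$, it is unramified outside $S\cup Q$ and compatible with the diamond operators.
\item[(ii)] At level $K$ at $p$ and with coefficients $\sigma^\circ(\lambda,\tau)/\varpi^s$, the map from $R_v$ to the Hecke algebra factors through $R_v(\sigma(\lambda,\tau))$ for every $v\mid p$.
\item[(iii)] In (ii) with $\tau$ trivial, let $t$ be a spherical Hecke operator at $v\mid p$. Let $\eta(t)\in R_v(V_\lambda)[1/p]$ be the corresponding function of crystalline Frobenius. For some $a$ independent of $s$ and the tame level, $p^at$ and $p^a\eta(t)$ are integral and have the same image in the Hecke algebra.
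\end{itemize}
\end{theorem}
\begin{proof}
Part (i) is \cite[Thms.~2.3.7, 3.1.1]{ACC}, applied as in \cite[\S6.5]{ACC}. Parts (ii) and (iii) are Hevesi's local-global compatibility theorem for torsion classes \cite{Hev}, which extends \cite{CN}. This is where Assumption \ref{ass}(ii) is needed.
\end{proof}

In particular there is a surjection $R\to\T/J$ with $J$ nilpotent, and we view $\Spec\T$ as a closed subset of $\Spec R$.

\section{Representations and completed homology}\label{s4}
\subsection{Infinitesimal characters and dimension}
In this subsection $G$ may be any finite product of groups $\GL_n(L)$ with $L/\Q_p$ finite, and $N=\sum[L:\Q_p]\binom n2$. There is no condition relating $p$ and $n$. Let $K_0\subset G$ be the small congruence subgroup specified in the proof below, $\mathfrak Z$ the centre of the enveloping algebra of $E\otimes_{\Q_p}\operatorname{Lie}G$, and $B=\O[[x_1,\dots,x_m]]$.

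\begin{proposition}\label{gk}
Let $M$ be a $B[[K_0]]$-module with a $\Lambda$-linear embedding into a finite free $\Lambda$-module $P$. Suppose that for every irreducible algebraic representation $V$, the action of $B$ descends to the image $M_V$ of $V\otimes_\Lambda M$ in $V\otimes_\Lambda P$. Suppose also that for each $z\in\mathfrak Z$ there is an analytic function $\zeta_z(x)$ on the open unit polydisc which acts on every $M_V$ by the scalar through which $z$ acts on $V$. Then $\dim M/\m_BM\leq N$.
\end{proposition}
\begin{proof}
\emph{Step 1: valuations.} Consider a factor $\GL_n(L)$, with ramification degree $e$, residue degree $f$ and uniformiser $\pi_L$. Let $u_1,\dots,u_f\in\O_L$ lift a basis of the residue field. Put $\gamma_{ij}=u_i\pi_L^{-j}$ for $0\leq j<e$, and let $(\beta_{ij})$ be the trace-dual basis. Choose positive integers $w_0,\dots,w_{e-1}$ such that the sequence $W_{ae+j}=p^aw_j$ is increasing and strictly convex; numbers nearly proportional to $p^{j/e}$ will do.

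For $c$ large, the elements $\exp(p^c\beta_{ij}E_{\mu\nu})$, over all factors, form an ordered basis of a uniform group $K_0$. Write them as $1+b_{ij,\mu\nu}$, and give $b_{ij,\mu\nu}$ the weight $w_j$. With $v(p)=1$ and $s,t>0$ rational, define on $B[[K_0]]$
\[
v_{s,t}\Big(\sum c_{\alpha\beta}\,x^\beta b^\alpha\Big)=\min\big(v(c_{\alpha\beta})+s|\beta|+t\,w(\alpha)\big).
\]
If $g\in K_0^{p^a}$, then $v_{s,t}(g-1)\geq\min(1,tp^a\min w)$. For $c$ large and $t$ small, exchanging two of the $b$'s therefore creates only terms of larger weight. By successive reordering, $v_{s,t}$ is multiplicative, with graded ring the commutative polynomial ring $k[\pi,x,\xi]$ on the symbols of $\varpi,x,b$. Let $D_{s,t}$ and $D_t$ be the completions of $B[[K_0]][1/p]$ and $\Lambda[1/p]$. Then $D=\varprojlim_tD_t$ is the locally analytic distribution algebra of $K_0$.

\emph{Step 2: the infinitesimal character.} Some power of $\m_B$ maps $M$ into $\n M$. So $\zeta_z$ converges to an operator on each $D_t\otimes_\Lambda M$, and $\theta_z=z-\zeta_z$ acts on $D\otimes_\Lambda M$. This module embeds in $D\otimes_\Lambda P$, as $D$ is flat over $\Lambda$ \cite[Thm.~5.2]{ST}. In turn $D\otimes_\Lambda P$ embeds in $\prod_VV\otimes_\Lambda P$, because polynomials in the matrix entries are dense in the locally analytic functions on $K_0$. By hypothesis $\theta_zM$ has zero image in this product, so $\theta_zM=0$.

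Write $M=B[[K_0]]^g/I$. It follows that $\theta_z$ times each standard basis vector lies in the closure of $I[1/p]$ in $D_{s,t}^g$.

\emph{Step 3: the graded module.} The \emph{initial form} of a non-zero element of $(B[[K_0]]/\varpi)^g$ is obtained by keeping the terms of least $x$-degree, and among them those of least weight. Let $I_0\subset k[x,\xi]^g$ be spanned by the initial forms of $I/\varpi I$, and put $\mathcal M=k[x,\xi]^g/I_0$. Then $\mathcal M/x\mathcal M$ is the graded module of $M/\m_BM$ for the weight filtration. We claim that, for $s$ fixed and small, and all sufficiently small $t$,
\begin{equation}\label{grI}
\gr_{s,t}I=I_0[\pi].
\end{equation}
Choose finitely many $f_i\in I$ whose initial forms generate $I_0$. For such $s,t$, these initial forms are the symbols of the $f_i$, which gives $\supset$. Choose monomials forming a basis of $\mathcal M$, and let $\Sigma\subset B[[K_0]]^g$ be the closed $\O$-span of their lifts. Then $I\cap\Sigma=0$. Indeed, $M$ is $\O$-torsion-free, so a non-zero element of $I\cap\Sigma$ could be taken prime to $\varpi$, and its initial form would be a relation in $\mathcal M$ among basis monomials.

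By successive division of symbols, any $f\in I$ can be written as $\sum a_if_i+f'$, with $f'\in\Sigma$ and all terms of valuation at least $v_{s,t}(f)$. Then $f'=0$, and (\ref{grI}) follows.

\emph{Step 4: symbols of central elements.} Fix a factor and an embedding $\iota\colon L\to E$. The elements
\[
X_{\mu\nu}=\sum_{i,j}\iota(\gamma_{ij})\log(1+b_{ij,\mu\nu})
\]
are $p^c$ times the matrix units in the $\iota$-component of the Lie algebra. For $l=ae+j$, the terms in $b_{ij,\mu\nu}^{p^a}$ have valuation $tW_l-l/e$. Every other term has larger valuation than one of these. Take $t^{-1}=e(W_{l+1}-W_l)$. By convexity, the minimum $\epsilon_l$ is attained at $l$ and $l+1$ only. As $l\to\infty$ we have $t\to0$ and $\epsilon_l\to-\infty$. The symbol of the matrix $X$ is
\[
\bar X=c'\pi^{a'}y_l+c''\pi^{a''}y_{l+1},\qquad (y_{ae+j})_{\mu\nu}=\sum_i\overline{\iota(u_i)}\,\xi_{ij,\mu\nu}^{\,p^a},
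\]
with $c',c''\in k^\times$ and $a'\neq a''$.

Let $Q$ be the coefficient of the characteristic polynomial which is homogeneous of degree $d$, where $1\leq d\leq n$. There is $z\in\mathfrak Z$ equal to $Q(X)$ plus terms of lower order. For large $l$, those terms and $\zeta_z$ have valuation greater than $d\epsilon_l$. Thus $Q(\bar X)$ is the component of $\theta_z$ in degree $d\epsilon_l$. By Steps 2 and 3 it kills $\mathcal M[\pi^{\pm1}]$, so each of its coefficients with respect to $\pi$ kills $\mathcal M$.

Hence, on the support of $\mathcal M/x\mathcal M$, the pair $(y_l,y_{l+1})$ is nilpotent for all large $l$. We have $y_{l+ef}=\Phi(y_l)$, with $\Phi$ as in Lemma \ref{chain}. Moreover $y_l,\dots,y_{l+ef-1}$ determine the coordinates $\xi$ of this factor on $\bar k$-points, because the Moore matrix of the $\bar u_i$ is invertible. Lemma \ref{chain}, applied to each factor, bounds the dimension of the support by $N$.
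\end{proof}

\subsection{The closed fibre of completed homology}
We return to the global notation. Suppose that a power series ring $B$ maps to $\T$ and surjects onto $\T/J$. Then $\Ht/\m_B\Ht$ and $\Ht/\m_\T\Ht$ have the same dimension, as one sees by filtering by powers of $J$.

\begin{proposition}\label{fibre}
We have $\dim\Ht/\m_\T\Ht\leq N$.
\end{proposition}
\begin{proof}
By the Hochschild--Serre spectral sequence and Lemma \ref{dev}(i), we may enlarge $S$ and shrink $U^p$. We may then twist by a character of finite order, and so assume that $\rhobar\oplus\rhobar^{c,\vee}\bar\varepsilon^{1-2n}$ is decomposed generic, as in the proof of \cite[Cor.~4.4.8]{ACC}.

Let $X'$ be the locally symmetric space of the quasi-split group $\mathrm U(n,n)/F^+$, at a small tame level decomposed along the Siegel parabolic with Levi part $U^p$. It has dimension $2d$, where $d=n^2[F^+:\Q]$. The group at $p$ is a product of groups $\GL_{2n}(F_v)$, with flag variety of dimension $N+d$. In this proof $\Lambda$ is the Iwasawa algebra of its subgroup $K_0$. Let $\m'$ be the pullback of $\m$ under the Satake map, and $\m''$ its dual. After localising at either ideal, the following hold.
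\begin{itemize}
\item At each level, $H_i(X',k)=0$ for $i<d$, and $H_i^{\BM}(X',k)=0$ for $i>d$ \cite[Thm.~1.1]{CS}.
\item Only the Siegel stratum contributes to the boundary \cite[\S2.4]{ACC}. Its completed homology is induced from the spaces for $\GL_n/F$, which have dimension $d-1$. So $\Ht_i(\partial X')=0$ for $i\geq d$.
\end{itemize}
The boundary sequence now shows that $\Ht_*(X')$ is concentrated in degree $d$, where it embeds in $\Ht_d^{\BM}(X')$. It also shows that $\Ht^{\BM}_{i+1}(X')$ surjects onto $\Ht_i(\partial X')$ for all $i$.

Put $M=\Ht_d(X')_{\m''}$. The minimal complex of free $\Lambda$-modules computing Borel--Moore homology lives in degrees at most $d$, so $M$ embeds in its degree $d$ term $P$. For an algebraic representation $V$, the space $M_V$ is the image of $H_d(X'_{K_0},V)_{\m''}$ in Borel--Moore homology. This interior homology is a semisimple Hecke module, whose eigensystems come from discrete automorphic representations cohomological for $V$. By Shin's base change theorem \cite[Thm.~A.1]{Shi}, used as in \cite[Thm.~2.3.3]{ACC}, they have $2n$-dimensional Galois representations with Hodge--Tate weights given by the infinitesimal character of $V$.

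Since $M$ embeds in $\prod_VM_V$, these representations glue to a determinant over the Hecke algebra of $M$ \cite[Ex.~2.32]{Che14}. So the pseudodeformation ring acts on $M$; write it as a quotient of a power series ring $B$. The coefficients of the Sen polynomials are analytic functions on its rigid generic fibre \cite{DPS,PQ}, and they lift to the open polydisc. The Harish-Chandra isomorphism turns them into functions $\zeta_z$ as in Proposition \ref{gk}. Hence $\dim M/\m_BM\leq N+d$.

The Koszul complex of $M$ on generators of $\m_B$ thus has homology of dimension at most $N+d$, and so does its derived $\Lambda$-dual. By Lemma \ref{dev}, each $\Ext^j_\Lambda(M,\Lambda)$ has dimension at most $N+d$ modulo $\m_B$. Poincar\'e duality \cite[\S1.3]{CE} identifies this module with $\Ht^{\BM}_{d-j}(X')_{\m'}$. So the same bound holds for $\Ht_i(\partial X')_{\m'}$.

By \cite[Thm.~5.4.1]{ACC}, the latter has a Hecke-equivariant quotient obtained by inducing $\Ht_i/\m_\T\Ht_i$ from the Siegel parabolic subgroup of $K_0$. This quotient is killed by $\m_B$. Induction preserves codimension, so it raises dimension by $d$. The proposition follows.
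\end{proof}

\section{Main results}\label{s5}
\subsection{Patching}
We need the patched complex of \cite{GN} with an action of $G$ on its terms. We construct it with ultraproducts, following Scholze \cite[\S9]{Sch18}. For a complex $C$ of right $\O[[K]]$-modules, write $C(\sigma)=C\otimes_{\O[[K]]}\sigma$.

\begin{proposition}\label{patch}
There are rings
\[
S_\infty=\O[[y_1,\dots,y_{r+l_0}]],\quad B=S_\infty[[x_1,\dots,x_m]],\quad R_\infty=\Big(\widehat\bigotimes_{v\in S}R_v\Big)[[X_1,\dots,X_g]],
\]
and surjections $B\to R_\infty\to R$ whose composite kills the $y_i$, the second being $R_v$-linear for each $v$. There is also a complex $C$ of projective profinite $S_\infty[[K]]$-modules, with commuting actions of $S_\infty[x_1,\dots,x_m]$ and of $G\supset K$. They have the following properties, for $\sigma=\sigma(\lambda,\tau)$.
\begin{itemize}
\item[(i)] The quotient $R_\infty(\sigma)$ defined by the $R_v(\sigma)$ is zero or $\O$-flat of pure relative dimension $r$.
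\item[(ii)] There is a flat local map $A=\O[[f_1,\dots,f_r]]\to S_\infty$ such that $C$ is homotopy equivalent to a bounded complex $P$ of finite projective $A[[K]]$-modules. The action of $S_\infty[x]$ on $P$, up to homotopy, extends continuously to $B$.
\item[(iii)] $C/(y)$ computes the $\m$-localised homology of tame level $U^p$. In particular $H_*(C/(y))=\Ht$, on which $B$ acts through a lift $B\to\T$ of $B\to R\to\T/J$.
\item[(iv)] $H_*(C(\sigma^\circ))$ is supported on $\Spec R_\infty(\sigma)\subset\Spec B$. For $\sigma=V_\lambda$, the spherical Hecke eigenvalues above $p$ at a point in characteristic $0$ match its crystalline Frobenius.
\end{itemize}
\end{proposition}
\begin{proof}
Let $\mathcal T$ be the power series ring in $n^2|S|-1$ framing variables. By \cite[\S6.2]{ACC} there are Taylor--Wiles sets $Q_u$ of level $u\geq1$ and fixed size $q$, with residue characteristics split in $F_0$, whose framed deformation rings $R_u\widehat\otimes\mathcal T$ are quotients of $R_\infty$ with $g=nq-n^2[F^+:\Q]$. Put $S_\infty=\mathcal T[[\Z_p^{nq}]]$, where $\Z_p^{nq}$ surjects onto the diamond operators, and $r=n^2|S|+nq-n[F^+:\Q]$. Then (i) follows from \S\ref{local}.

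Fix a bounded below complex of injective smooth representations of $\G(\A_F^\infty)$ whose $U$-invariants compute $R\Gamma(X_U,E/\O)$ for good $U$. Take its invariants under the tame level $U_1^p(Q_u)$, and localise at the Taylor--Wiles maximal ideal. Let $C_u$ be the completed tensor product of the Pontryagin dual with $\mathcal T$.

Let $W$ be an $S_\infty[[K]]$-module of finite order. For large $u$, the complex $C_u\otimes_{S_\infty[[K]]}W$ is exact in $W$, and computes the localised homology of level $KU_0^p(Q_u)$ with coefficients in $W$. If the $y_i$ kill $W$, this is $H_*(X_{KU^p},W)_\m$ \cite[\S6.5]{ACC}. So for any $W$ its order is bounded independently of $u$.

Fix a non-principal ultrafilter $\mathfrak F$. Define $C^\vee$ to be the subcomplex of $\prod_{\mathfrak F}C_u^\vee$ of vectors killed by an open ideal of $S_\infty[[K]]$. It is stable under $G$. As $W$ is finitely presented,
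\[
(C\otimes W)^\vee=\prod\nolimits_{\mathfrak F}(C_u\otimes W)^\vee .
\]
Hence $C$ has projective terms, and $H_*(C\otimes W)$ is the ultraproduct of the finite groups $H_*(C_u\otimes W)$. In particular $C$ is perfect over $S_\infty[[K]]$.

Lift the maps $S_\infty\to R_u\widehat\otimes\mathcal T$ to $R_\infty$. Limits along $\mathfrak F$ give $S_\infty\to R_\infty\to R$. Send the $x_j$ to generators of the maximal ideal of $R_\infty$. By Theorem \ref{lgc}(i) and Hochschild--Serre, $R_u\widehat\otimes\mathcal T$ maps to the Hecke algebra of all the $H_*(C_u\otimes W)$, modulo an ideal of bounded nilpotence degree. Choose a $\mathcal T$-linear combination $x_{j,u}$ of spherical Hecke operators which agrees with a lift of the image of $x_j$ for all $W$ of order at most $u$. Let $x_j$ act on $C$ by $(x_{j,u})_u$. For each fixed $W$, the relations in Theorem \ref{lgc} and those defining $R_\infty$ as a quotient of $B$ then hold up to a bounded power, for $\mathfrak F$-almost all $u$. Passing to the limit gives (iii) and (iv).

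It remains to find $A$. Every simple $k[[K]]$-module $W$ is the restriction of a simple algebraic module. By induction on the highest weight, it lies in the triangulated category generated by finitely many $V_\lambda^\circ/\varpi$. By (i) and (iv), the finite $S_\infty$-module $H_*(C(W))$ therefore has dimension at most $r$. There are finitely many $W$. By prime avoidance we can choose a regular sequence $\varpi,f_1,\dots,f_r$ in $S_\infty$ which cuts all their supports down to the closed point. Then each $C\otimes_{A[[K]]}W$ has homology of finite order, so the minimal model $P$ of $C$ over $A[[K]]$ is bounded with finitely generated terms. The $x_j$ and $y_i$ act nilpotently on this homology, hence topologically nilpotently on $P$. This proves (ii).
\end{proof}

\subsection{Euler characteristics}
The groups $H_i(C(\sigma))$ are finite over $A[1/p]$. For an irreducible component $\cY$ of $\Spec R_\infty(\sigma)[1/p]$, let $m_\sigma(\cY)$ be the alternating sum of their lengths at its generic point.

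Let $x$ be an $\overline E$-point of $B$, with image $a$ in $\Spec A$. Let $\chi_\sigma(x)$ be the Euler characteristic of the generalised $x$-eigenspace in $H_*(P(\sigma)\otimes_{A,a}\overline E)$. After completion at $a$, this eigenspace lifts to a direct summand of $P(\sigma)$. Computing its Euler characteristic at the generic point gives
\begin{equation}\label{chi}
\chi_\sigma(x)=\sum_{\cY\ni x}m_\sigma(\cY)\deg_x(\cY/A),
\end{equation}
where $\cY$ runs over the components with $m_\sigma(\cY)\neq0$, and the local degrees are positive.

Let $Y\subset\Spec R_\infty[1/p]$ be the reduced Zariski closure of the union, over all $\lambda$, of the crystalline components $\cY$ with $m_{V_\lambda}(\cY)\neq0$.

We will use the action of $G$ as follows. For algebraic $V$, the limit under transfer of the groups $H_i(C\otimes_{\O[[K']]}V)$ is a smooth $G$-representation, whose $K'$-invariants recover these groups. The same holds after base change over $A$, or after replacing $C$ by a Koszul complex on elements of $S_\infty[x]$.

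\begin{proposition}\label{start}
The point $\rho$ lies in $Y$.
\end{proposition}
\begin{proof}
Choose $\sigma=\sigma(\lambda,\tau)$ to which $\Pi$ contributes. Localise $C(\sigma)$ at the prime $(y)$ of $S_\infty$. We get a perfect complex over a regular local ring of dimension $r+l_0$. Its fibre has homology in degrees $[q_0,q_0+l_0]$, and its homology has dimension at most $r$. By \cite[Lem.~6.2]{CG}, it has a single homology group, which is Cohen--Macaulay of dimension $r$. The support of this group contains $\rho$. So $\rho$ lies on a component $\cY_0$ with $m_\sigma(\cY_0)\neq0$. Let $f\in B$ vanish on $Y$. We show that it vanishes on $\cY_0$.

Let $b\in fB$. Write the terms of $P$ as summands of free modules, and represent $b$ by matrices over $A[[K]]$. The alternating sum of their traces is an $A$-valued measure $\mu_b$ on $K$. For any $\sigma'=\sigma(\lambda',\tau')$, computing the trace of $b$ on $P(\sigma')$ in two ways gives
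\begin{equation}\label{trace}
\int_K\tr\sigma'\,d\mu_b=\sum_\cY m_{\sigma'}(\cY)\operatorname{Tr}_{\cY/A}(b).
\end{equation}
For algebraic $\sigma'$ the right side is zero. By polynomial approximation, $\mu_b$ kills every continuous function of the characteristic polynomial.

Let $\theta=\tr\sigma(\tau)$, extended by zero to $G$. Let $\phi$ be a locally constant function of the characteristic polynomial on $K$, supported on regular semisimple elements. The orbital integrals of $1_K$ at such elements are positive. So there is another such function $\phi'$, namely $\phi$ times the ratio of the orbital integrals of $\theta$ and $1_K$, for which $\theta\phi$ and $1_K\phi'$ have the same orbital integrals. Both have regular semisimple support, so every invariant distribution on $G$ takes the same value on them.

On locally constant class functions on $K$, the measure $\mu_b$ is the restriction of such a distribution. Indeed, it is the alternating sum of the characters, twisted by $b$, of the admissible $G$-representations $\varinjlim H_i(C\otimes_{\O[[K']]}E)\otimes_A\operatorname{Frac}A$. Thus $\int\theta\phi\,d\mu_b=\int\phi'\,d\mu_b=0$. By uniform approximation, $\int\theta\phi\,d\mu_b=0$ for every continuous function $\phi$ of the characteristic polynomial which vanishes off the regular semisimple set.

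Let $\Delta$ be the product of the discriminants of the characteristic polynomials over all embeddings of $F$. It is a non-zero virtual algebraic character. Since $\Delta(g^{-1})\tr V_\lambda(g)$ is non-zero, there is an irreducible algebraic $V$ such that $\phi=\Delta\tr V=\sum_\nu c_\nu\tr V_\nu$ has $c_\lambda\neq0$. With this $\phi$, (\ref{trace}) gives
\[
\sum_\nu c_\nu\sum_\cY m_{\sigma(\nu,\tau)}(\cY)\operatorname{Tr}_{\cY/A}(b)=0\qquad\text{for all }b\in fB.
\]
Components for different $\nu$ are distinct, because their Hodge--Tate weights differ. By the Chinese remainder theorem over $\operatorname{Frac}A$, and the non-degeneracy of the trace form, $f$ vanishes on each component with a non-zero coefficient. One of these is $\cY_0$.
\end{proof}

\subsection{The infinite fern}
Let $I\subset K$ be the Iwahori subgroup and $T\subset G$ the diagonal torus. Let $\widehat T$ and $\cW$ be the character varieties of $T$ and $T\cap K$, so that $\dim\cW=n[F:\Q]$. Write $\mathfrak A$ and $\mathfrak B$ for the rigid generic fibres of $A$ and $B$. For $\kappa\in\cW$, let $\cA_\kappa$ be the locally analytic induction of $\kappa$ to $I$, with its usual action of the monoid $IT^+I$.

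Since $G$ acts on $C$, the operators $[ItI]$ act on $C\otimes_{\O[[I]]}\cA_\kappa$ by the usual formula. Transported to $P\otimes_{\O[[I]]}\cA_\kappa$, they become matrices with entries in $A[[I]]\,t\,A[[I]]$. For strictly contracting $t$ they are compact at each radius of analyticity. So $C$ and $P$ have the properties of the ad\`elic and Borel--Serre complexes from which overconvergent homology is built in \cite[\S4]{Urb} and \cite[\S\S2--4]{Han}. That construction, over the base $\mathfrak A\times\cW$, gives the following. For each slope bound $h$, every point has arbitrarily small affinoid neighbourhoods $\cU$ carrying a perfect complex $P_\cU^{\leq h}$, with commuting actions of $B$ and $T$ in the derived category. Its fibre at $(a,\kappa)$ computes the slope $\leq h$ part of
\[
H_*\big((P\otimes_{A,a}\overline E)\otimes_{\O[[I]]}\cA_\kappa\big).
\]
An eigensystem, together with $(a,\kappa)$, is recorded by a point $(x,\delta)\in\mathfrak B\times\widehat T$. We normalise $\delta$ so that, for a refined unramified principal series in weight $\lambda$, it is the character of \S\ref{local}. Let $\chi(x,\delta)$ be the Euler characteristic of the generalised eigenspace.

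If $\delta$ has dominant algebraic weight $\lambda$, define $\chi^{\mathrm{cl}}(x,\delta)$ in the same way with $V_\lambda$ in place of $\cA_\lambda$. The locally analytic BGG resolution of $V_\lambda$ by the modules $\cA_{w\cdot\lambda}$ (\cite{Jon}, \cite[\S3.3]{Urb}) gives
\begin{equation}\label{bgg}
\chi^{\mathrm{cl}}(x,\delta)=\sum_w(-1)^{\ell(w)}\chi(x,w\cdot\delta).
\end{equation}
If the slope of $\delta$ is bounded and $\lambda$ is far enough from the walls, the terms with $w\neq1$ have negative slope and vanish.

Suppose that the $\varphi_i$ in $\delta$ satisfy $\varphi_i/\varphi_j\notin\{1,q_v\}$ at each $v\mid p$. Then only one irreducible smooth $G$-representation has this eigensystem in its $I$-invariants. It is the unramified principal series, and the eigensystem has multiplicity one. So $\chi^{\mathrm{cl}}(x,\delta)$ is the virtual multiplicity of this representation at $x$. By Proposition \ref{patch}(iv),
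\begin{equation}\label{sph}
\chi^{\mathrm{cl}}(x,\delta)=\begin{cases}\chi_{V_\lambda}(x)&\text{if $x\in\Spec R_\infty(V_\lambda)$ and $\delta$ comes from a refinement of $x$,}\\0&\text{otherwise.}\end{cases}
\end{equation}

Let $\Xtri\subset\mathfrak B\times\widehat T$ be the product of the $X_{\mathrm{tri},v}$ with the rigid generic fibres of the remaining factors of $R_\infty$.

\begin{lemma}\label{family}
Suppose that $\chi(x,\delta)\neq0$ and that $\delta$ has algebraic weight, dominant or not. Then $(x,\delta)$ lies in $\Xtri\cap(Y^{\rig}\times\widehat T)$, and this space has dimension at least $r+n[F:\Q]$ there.
\end{lemma}
\begin{proof}
Enlarge $E$ so that $(x,\delta)$ is rational, and let $(a,\kappa)$ be its image in $\mathfrak A\times\cW$. The operators from $B$ and $T$ generate a finite commutative $\O(\cU)$-algebra of endomorphisms of $P_\cU^{\leq h}$. Shrink $\cU$ to a polydisc over which the spectrum of this algebra has an open and closed subspace $\mathcal Z$ with $(x,\delta)$ as its only point over $(a,\kappa)$. The corresponding summand of $P_\cU^{\leq h}$ is perfect, so all its fibres have Euler characteristic $\chi(x,\delta)\neq0$. Hence every point of $\cU$ lies below some $(x',\delta')\in\mathcal Z$ with $\chi(x',\delta')\neq0$.

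The points of $\cU$ with dominant algebraic weight $\lambda'$ far from the walls are Zariski dense. Above them we have $\chi=\chi^{\mathrm{cl}}$. Moreover each $\delta'(t)$ has bounded valuation on $\mathcal Z$, so the valuations of the $\varphi'_i$ are far apart and (\ref{sph}) applies. Thus $\delta'$ comes from a refinement of $x'$, and $\chi_{V_{\lambda'}}(x')\neq0$. By Theorem \ref{tri}(ii) and (\ref{chi}), the point $(x',\delta')$ lies in $\Xtri\cap(Y^{\rig}\times\widehat T)$.

The Zariski closure of these points in $\mathcal Z$ has an irreducible component which surjects onto $\cU$. This component contains $(x,\delta)$, has dimension $r+n[F:\Q]$, and maps with finite fibres to $\Xtri\cap(Y^{\rig}\times\widehat T)$.
\end{proof}

Call an $\overline E$-point $x$ \emph{good} if $\chi_{V_\lambda}(x)\neq0$ for some $\lambda$, if $x_v$ is benign for $v\mid p$, and if $x_v$ is a regular point of $R_v[1/p]$ for the other $v\in S$. By (\ref{chi}), Theorem \ref{tri}(i) and the reducedness of $R_v$ for $v\nmid p$, good points are Zariski dense in each $\cY$ with $m_{V_\lambda}(\cY)\neq0$. They are therefore Zariski dense in $Y$.

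\begin{proposition}\label{fern}
$Y$ is a union of irreducible components of $\Spec R_\infty[1/p]$.
\end{proposition}
\begin{proof}
Each component of $Y$ contains a good point $x$ at which $Y$ is regular. Let $\delta$ come from any refinement of $x$. For $w\neq1$ we have $(x,w\cdot\delta)\notin\Xtri$, so $\chi(x,w\cdot\delta)=0$ by Lemma \ref{family}. Then (\ref{bgg}) and (\ref{sph}) give $\chi(x,\delta)=\chi_{V_\lambda}(x)\neq0$.

By Theorem \ref{tri}(ii), $\Xtri$ is smooth of dimension $r+n[F:\Q]$ at $(x,\delta)$. By Lemma \ref{family}, a neighbourhood of this point in $\Xtri$ maps into $Y^{\rig}$. As this holds for every refinement, Theorem \ref{tri}(iii) shows that $Y$ and $\Spec R_\infty[1/p]$ have the same tangent space at $x$. Since $Y$ is regular at $x$, the proposition follows.
\end{proof}

\subsection{The main theorem}
Put $H=H_*(C)$, and fix $K_0\subset K$ as in \S\ref{iwasawa}. The complex $C/(y)$ is quasi-isomorphic to the Koszul complex of $C$ on the $y_i$. So Proposition \ref{fibre} and Lemma \ref{dev} give $\dim H/\m_BH\leq N$.

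\begin{lemma}\label{large}
The module $H$ is large at every good point.
\end{lemma}
\begin{proof}
Let $x$ be good of weight $\lambda$, and enlarge $E$ so that it is rational. Let $C_x$ be the Koszul complex of $C$ on the elements $y_i-y_i(x)$ and $x_j-x_j(x)$. As $\chi_{V_\lambda}(x)\neq0$, the homology of $C(V_\lambda)$ is non-zero at $x$, so $H_*(C_x(V_\lambda))\neq0$. Its spherical Hecke eigenvalues are those attached to $x$. Since $x$ is $\varphi$-generic, the smooth representation $\varinjlim H_*(C_x\otimes_{\O[[K']]}V_\lambda)$ has a full principal series as a subquotient. Counting $K_m$-orbits on the flag variety gives
\[
\dim_EH_*(C_x\otimes_{\O[[K_m]]}V_\lambda)\gg p^{mN}.
\]
If $H$ were not large at $x$, then by Lemma \ref{dev} the finite $\Lambda$-modules $H_i(C_x)$ would have dimension at most $N$. The hyperhomology spectral sequence and Lemma \ref{growth} would then bound the left side by $O(p^{m(N-1)})$.
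\end{proof}

\begin{theorem}\label{main}
Let $F$ be an imaginary CM field and $\Pi$ a regular algebraic cuspidal automorphic representation of $\GL_n(\A_F)$, with Galois representation $\rho$. Let $S$ and $U^p$ be as in \S\ref{setup}, and suppose that Assumption \ref{ass} holds.

Then there are irreducible components $\mathcal C_v\ni\rho_v$ of $\Spec R_v$, for $v\in S$, with the following property. The closed subset $Z\subset\Spec R$ of points mapping to every $\mathcal C_v$ is contained in $\Spec\T$. Moreover, for each closed point $\p$ of $Z[1/p]$, some eigenspace $\Hom_\O^{\mathrm{cts}}(\Ht_i,E)[\p]$ is non-zero, of Gelfand--Kirillov dimension $N$. In particular:
\begin{itemize}
\item[(a)] If $\operatorname{WD}(\rho_v)$ is generic for all $v\in S$, then $Z$ contains every irreducible component of $\Spec R$ through $\rho$. The surjection $R_\rho^\wedge\to(\T/J)_\rho^\wedge$ of completed local rings has nilpotent kernel. It is an isomorphism if $R_\rho^\wedge$ is reduced, for instance if $H^2(\Gamma_{F,S},\ad^0\rho)=0$.
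\item[(b)] If $\Spec R_v$ is irreducible for all $v\in S$, then $R^{\red}\cong\T^{\red}$ and $\dim\Ht=\dim R+N$. Equivalently, $\codim\Ht=l_0-(\dim R-2-n^2[F^+:\Q])$.
\end{itemize}
\end{theorem}

\begin{remark}
The spectrum of $R_v$ is irreducible if $\Hom_{\Gamma_{F_v}}(\rhobar,\rhobar(1))=0$, since $R_v$ is then formally smooth. For $v\mid p$ it is irreducible whenever $\zeta_p\notin F_v$ \cite{BIP}. When $p$ is totally split, the ideal $J$ can be removed using \cite[Thm.~6.1.4]{CGH}, as is done in \cite{Mol24}. Assumptions \ref{ass}(i), (ii) and decomposed genericity come from the results quoted in Theorem \ref{lgc} and Proposition \ref{fibre}, and from the choice of Taylor--Wiles primes. The conditions on $F_0$, on local degrees and on decomposed genericity are not among the hypotheses of \cite{Mol24}, where local-global compatibility is assumed.
\end{remark}

\begin{proof}[Proof of Theorem \ref{main}]
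By Propositions \ref{start} and \ref{fern}, $Y$ contains an irreducible component of $\Spec R_\infty[1/p]$ through $\rho$. Let $\q\subset B$ be its prime ideal. By \cite[Lem.~3.3]{BLGHT}, $\Spec B/\q$ is the closed subset of $\Spec R_\infty$ defined by a tuple of local components $\mathcal C_v$. Thus $Z=\Spec B/\q\cap\Spec R$.

Good points are Zariski dense in $\Spec(B/\q)[1/p]$. Apply Lemma \ref{large} and then Proposition \ref{semi} to $H/\q H$. We find that $H$ is large at every one-dimensional prime containing $\q$.

Let $\p$ be a one-dimensional prime in $Z$, viewed as a prime of $B$. It contains the $y_i$. By Lemma \ref{dev} with $\fb=\p$, the module $\Ht=H_*(C/(y))$ is large at $\p$. So $\p$ lies in the support of $\Ht$, and hence in $\Spec\T$. Such primes are dense in $Z$, so $Z\subset\Spec\T$. Filtering by powers of $J$ shows that $\Ht$ remains large after dividing by the corresponding prime of $\T$. If $p\notin\p$, taking continuous duals gives the assertion about eigenspaces.

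If $\operatorname{WD}(\rho_v)$ is generic, then $\Hom_{\Gamma_{F_v}}(\rho,\rho(1))=0$. So $\rho_v$ is a regular point of $R_v[1/p]$, and $\mathcal C_v$ is the only component through it. Every irreducible closed subset of $\Spec R$ through $\rho$ then lies in $Z$. Finally, $R_\rho^\wedge$ is the completed tensor product of its fixed-determinant quotient with the deformation ring of a character in characteristic $0$. The latter is formally smooth, and so is the former if $H^2(\Gamma_{F,S},\ad^0\rho)=0$. This proves (a).

In case (b) we have $Z=\Spec R$, so $R^{\red}\cong\T^{\red}$. Lemma \ref{dimformula}, applied to a component of maximal dimension, gives $\dim\Ht\geq\dim R+N$. Cutting by a system of parameters of $R$ and using Proposition \ref{fibre} gives the reverse inequality. The last formula follows from $\codim\Ht=1+n^2[F:\Q]-\dim\Ht$.
\end{proof}

\begin{thebibliography}{BLGHT11}
\bibitem[ACC+23]{ACC} P.~Allen, F.~Calegari, A.~Caraiani, T.~Gee, D.~Helm, B.~Le~Hung, J.~Newton, P.~Scholze, R.~Taylor, J.~Thorne, \emph{Potential automorphy over CM fields}, Ann. of Math. 197 (2023).
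\bibitem[BLGHT11]{BLGHT} T.~Barnet-Lamb, D.~Geraghty, M.~Harris, R.~Taylor, \emph{A family of Calabi--Yau varieties and potential automorphy II}, Publ. RIMS 47 (2011).
\bibitem[BIP23]{BIP} G.~B\"ockle, A.~Iyengar, V.~Pa\v{s}k\={u}nas, \emph{On local Galois deformation rings}, Forum Math. Pi 11 (2023).
\bibitem[BHS17]{BHS17} C.~Breuil, E.~Hellmann, B.~Schraen, \emph{Une interpr\'etation modulaire de la vari\'et\'e trianguline}, Math. Ann. 367 (2017).
\bibitem[BHS19]{BHS19} C.~Breuil, E.~Hellmann, B.~Schraen, \emph{A local model for the trianguline variety and applications}, Publ. Math. IH\'ES 130 (2019).
\bibitem[CE12]{CE} F.~Calegari, M.~Emerton, \emph{Completed cohomology---a survey}, LMS Lecture Note Ser. 393 (2012).
\bibitem[CG18]{CG} F.~Calegari, D.~Geraghty, \emph{Modularity lifting beyond the Taylor--Wiles method}, Invent. Math. 211 (2018).
\bibitem[CGH+20]{CGH} A.~Caraiani, D.~Gulotta, C.-Y.~Hsu, C.~Johansson, L.~Mocz, E.~Reinecke, S.-C.~Shih, \emph{Shimura varieties at level $\Gamma_1(p^\infty)$ and Galois representations}, Compos. Math. 156 (2020).
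\bibitem[CN23]{CN} A.~Caraiani, J.~Newton, \emph{On the modularity of elliptic curves over imaginary quadratic fields}, arXiv:2301.10509.
\bibitem[CS24]{CS} A.~Caraiani, P.~Scholze, \emph{On the generic part of the cohomology of non-compact unitary Shimura varieties}, Ann. of Math. 199 (2024).
\bibitem[Che11]{Che11} G.~Chenevier, \emph{On the infinite fern of Galois representations of unitary type}, Ann. Sci. \'ENS 44 (2011).
\bibitem[Che13]{Che13} G.~Chenevier, \emph{Sur la densit\'e des repr\'esentations cristallines de $\operatorname{Gal}(\overline{\Q}_p/\Q_p)$}, Math. Ann. 355 (2013).
\bibitem[Che14]{Che14} G.~Chenevier, \emph{The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings}, LMS Lecture Note Ser. 414 (2014).
\bibitem[DPS25]{DPS} G.~Dospinescu, V.~Pa\v{s}k\={u}nas, B.~Schraen, \emph{Infinitesimal characters in arithmetic families}, Selecta Math. (2025).
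\bibitem[Eme14]{Eme} M.~Emerton, \emph{Completed cohomology and the $p$-adic Langlands program}, Proc. ICM 2014.
\bibitem[GN22]{GN} T.~Gee, J.~Newton, \emph{Patching and the completed homology of locally symmetric spaces}, J. Inst. Math. Jussieu 21 (2022).
\bibitem[Gin01]{Gin} V.~Ginzburg, \emph{The global nilpotent variety is Lagrangian}, Duke Math. J. 109 (2001).
\bibitem[Han17]{Han} D.~Hansen, \emph{Universal eigenvarieties, trianguline Galois representations, and $p$-adic Langlands functoriality}, J. reine angew. Math. 730 (2017).
\bibitem[HMS22]{HMS} E.~Hellmann, C.~Margerin, B.~Schraen, \emph{Density of automorphic points in deformation rings of polarized global Galois representations}, Duke Math. J. 171 (2022).
\bibitem[Hev24]{Hev} B.~Hevesi, \emph{Ordinary parts and local-global compatibility at $\ell=p$}, arXiv:2311.13514.
\bibitem[Iva26]{Iva} J.~Ivan\v{c}i\'c, \emph{Local-global compatibility with $p$-adic Langlands program for completed (co)homology of $\GL_2$ over CM fields}, arXiv:2611.24802.
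\bibitem[IM26]{IM} J.~Ivan\v{c}i\'c, V.~McDonald, \emph{Infinitesimal characters for the completed cohomology of $\GL_n$ over CM fields}, arXiv:2605.03519.
\bibitem[Jon11]{Jon} O.~Jones, \emph{An analogue of the BGG resolution for locally analytic principal series}, J. Number Theory 131 (2011).
\bibitem[Kis08]{Kis} M.~Kisin, \emph{Potentially semi-stable deformation rings}, J. Amer. Math. Soc. 21 (2008).
\bibitem[MS18]{MS} L.~Ma, K.~Schwede, \emph{Perfectoid multiplier/test ideals in regular rings and bounds on symbolic powers}, Invent. Math. 214 (2018).
\bibitem[Mol24]{Mol24} D.~Molin, \emph{On completed homology and a conjecture of Venkatesh}, arXiv:2407.04228.
\bibitem[Mol26]{Mol26} D.~Molin, \emph{On derived Galois deformation rings in characteristic $0$ and a conjecture of Venkatesh}, arXiv:2611.28988.
\bibitem[Nak14]{Nak} K.~Nakamura, \emph{Zariski density of crystalline representations for any $p$-adic field}, J. Math. Sci. Univ. Tokyo 21 (2014).
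\bibitem[PQ25]{PQ} V.~Pa\v{s}k\={u}nas, J.~Quast, \emph{Infinitesimal characters and Lafforgue's pseudocharacters}, preprint (2025).
\bibitem[ST03]{ST} P.~Schneider, J.~Teitelbaum, \emph{Algebras of $p$-adic distributions and admissible representations}, Invent. Math. 153 (2003).
\bibitem[Sch15]{Sch15} P.~Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015).
\bibitem[Sch18]{Sch18} P.~Scholze, \emph{On the $p$-adic cohomology of the Lubin--Tate tower}, Ann. Sci. \'ENS 51 (2018).
\bibitem[Shi14]{Shi} S.~W.~Shin, \emph{On the cohomological base change for unitary similitude groups}, appendix to a paper of W.~Goldring, Compos. Math. 150 (2014).
\bibitem[Sho18]{Sho} J.~Shotton, \emph{The Breuil--M\'ezard conjecture when $l\neq p$}, Duke Math. J. 167 (2018).
\bibitem[Sor26a]{Sor} R.~Sorgdrager, \emph{Gelfand--Kirillov bound for $p$-adic Banach representations with infinitesimal character for $\GL_2$ and quaternion units}, arXiv:2602.08856.
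\bibitem[Sor26b]{SorT} R.~Sorgdrager, \emph{Gelfand--Kirillov dimensions and the $p$-adic Langlands program}, PhD thesis (2026).
\bibitem[Swa00]{Swa} I.~Swanson, \emph{Linear equivalence of ideal topologies}, Math. Z. 234 (2000).
\bibitem[Urb11]{Urb} E.~Urban, \emph{Eigenvarieties for reductive groups}, Ann. of Math. 174 (2011).
\bibitem[Ven02]{Ven} O.~Venjakob, \emph{On the structure theory of the Iwasawa algebra of a $p$-adic Lie group}, J. Eur. Math. Soc. 4 (2002).
\end{thebibliography}

\end{document}
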